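\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\Hh}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Boundary unique continuation for the Lam\'e system]{A boundary unique continuation result for the Lam\'e system in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Lam\'e system of isotropic elasticity in $\R^N$ near a traction-free or clamped boundary of class $C^{1,\alpha}$. We prove an almost monotonicity formula for a normalized energy, and a doubling inequality at boundary points. In particular, no nontrivial solution vanishes to infinite order at the boundary. We then show that one measurement determines a cavity in an elastic body with logarithmic stability. For $N\geq3$ the known rate was doubly logarithmic.
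\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The displacement $u$ of an isotropic elastic body in $\R^N$, $N\ge2$, satisfies at equilibrium the Lam\'e system
$$\LL u:=\dv\sigma(u)=0,\qquad \sigma(u)=\CC\nabla u:=2\mu\, e(u)+\lambda(\dv u)I,$$
where $e(u)$ is the symmetric part of $\nabla u$. A piece of boundary is \emph{traction-free} if $\sigma(u)\nu=0$ on it, as on the wall of a cavity or the lip of a crack. It is \emph{clamped} if $u=0$ on it.

Unique continuation at interior points is well understood. Alessandrini and Morassi \cite{am} proved that nontrivial solutions vanish to finite order when the moduli are $C^{1,1}$. This was extended to Lipschitz $\mu$ and bounded $\lambda$ in \cite{lnuw}, and doubling inequalities are given in \cite{klw}.

At boundary points, most results concern scalar equations. Doubling holds in Dini domains for the Dirichlet condition \cite{ae,kn}, and in $C^{1,1}$ domains for the Neumann condition \cite{ae}. See \cite{li} for Robin conditions and \cite{czz} for the Neumann problem in planar $C^{1,\alpha}$ domains. For elasticity the closest result is that of Morassi, Rosset and Vessella \cite{mrv}. They treat traction-free boundaries in dimension $2$, under strong smoothness assumptions, by passing to the Airy function and using the theorem of \cite{arv} on clamped plates. (For clamped plate eigenfunctions in higher dimensions, see \cite{lty}.) The Airy function is a planar tool. To our knowledge the following problem has remained open for $N\geq 3$, even for constant moduli and $C^\infty$ boundaries.

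\begin{prob}\label{pb}
Can a nontrivial solution of the Lam\'e system vanish to infinite order at a point of a traction-free or clamped boundary? Does it satisfy a doubling inequality there?
\end{prob}

We solve it in every dimension. Fix $\alpha\in(0,1)$ and $\Lambda\geq1$, and write $[\,\cdot\,]_\alpha$ for the H\"older seminorm. Throughout the paper the moduli are defined on $\R^N$ and satisfy
\begin{gather}
\mu\ge\Lambda^{-1},\qquad 2\mu+N\lambda\ge\Lambda^{-1},\qquad \mu+|\lambda|\le\Lambda,\label{ell}\\
{\rm Lip}(\mu)\le\Lambda,\qquad[\lambda]_\alpha\le\Lambda.\label{reg}
\end{gather}
We write $x=(x',x_N)$ and $\Omega=\{x_N>h(x')\}$, where
\begin{equation}\label{graph}
h(0)=0,\qquad\nabla h(0)=0,\qquad[\nabla h]_\alpha\le\Lambda.
\end{equation}
We set $\Omega_r=\Omega\cap B_r$, $\Gamma_r=\partial\Omega\cap B_r$ and $H(r)=\|u\|_{L^2(\Omega_r)}$.

\begin{thm}\label{main}
There are $r_0,C>0$, depending only on $N,\alpha,\Lambda$, with the following property. Let $R\le r_0$, and let $u\in H^1(\Omega_{2R};\R^N)$ solve $\LL u=0$, with $\Gamma_{2R}$ traction-free or clamped. If $H(R)>0$, then
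$$H(2r)\le\Big(\frac{2H(2R)}{H(R)}\Big)^{C}H(r)\qquad\text{for all }0<r\le R.$$
\end{thm}

\begin{cor}\label{sucp}
Let $u\in H^1$ solve $\LL u=0$ in a connected open set, and let $\Gamma$ be an open $C^{1,\alpha}$ portion of its boundary. Then $u\equiv0$ in each of the following cases.
\begin{enumerate}
\item $\Gamma$ is traction-free or clamped, and at some point of $\Gamma$ one has $H(r)=O(r^k)$ for every $k$.
\item $\Gamma$ is traction-free, and $u$ vanishes on a subset of $\Gamma$ of positive surface measure.
\end{enumerate}
\end{cor}

Much of the interest in Problem \ref{pb} comes from inverse problems. A cavity in an electric conductor is determined by one boundary measurement with a logarithmic modulus of continuity \cite{abrv}, and this type of modulus is optimal \cite{dr}. For an elastic body, Morassi and Rosset \cite{mr} obtained a $\log\log$ modulus, the loss being due to the lack of a boundary doubling inequality. The second logarithm was removed in the plane in \cite{mrv}. We remove it in all dimensions.

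Let $\BB\subset\R^N$ be a bounded $C^{1,\alpha}$ domain with connected boundary, and let $\Sigma\subset\partial\BB$ be relatively open and nonempty. Let $g\in H^{-1/2}(\partial\BB;\R^N)$ be nonzero and orthogonal to the space $\mathcal R$ of infinitesimal rigid motions. We denote by $\mathcal D$ the class of nonempty open sets $D\subset\BB$ such that
\begin{itemize}
\item $\dist(D,\partial\BB)\ge1/\Lambda$ and $\BB\setminus\overline D$ is connected;
\item for each $z\in\partial D$, in suitable orthonormal coordinates centered at $z$, the set $D$ coincides in $B_{1/\Lambda}$ with $\{x_N<h(x')\}$, for some $h$ satisfying \eqref{graph}.
\end{itemize}
Let $u_D$ solve the Lam\'e system in $\BB\setminus\overline D$, with traction $g$ on $\partial\BB$ and traction $0$ on $\partial D$.

\begin{thm}\label{cavity}
There are $C,\kappa>0$, depending only on $\BB,\Sigma,g,\lambda,\mu,\alpha,\Lambda$, such that for all $D_1,D_2\in\mathcal D$ and $\epsilon\in(0,1/2)$,
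$$\min_{\mathbf r\in\mathcal R}\|u_{D_1}-u_{D_2}-\mathbf r\|_{L^2(\Sigma)}\le\epsilon\quad\Longrightarrow\quad d_H(\overline{D_1},\overline{D_2})\le C|\log\epsilon|^{-\kappa}.$$
Here $d_H$ is the Hausdorff distance.
\end{thm}

Our choice of weights is related to an idea of Lemenant \cite{lem}, introduced for Mumford-Shah minimizers. For a harmonic function with a Neumann condition on a set $K$, integrating the energy by parts against a weight $W$ leaves the term $\int_Ku^2\partial_\nu W$. He observed that this term disappears when $W$ is radial and $K$ lies in a cone, because $\nabla W$ is then tangent to $K$. The spectrum of the spherical sections then yields a monotone normalized energy. Similarly, near the boundary we use weights with tangential gradient, and we read growth rates on the spectrum of the section.

To handle a system, we show that on a half-space the Lam\'e problem splits into a triangular chain of scalar Neumann and Dirichlet problems. Where \cite{lem} uses the first positive eigenvalue, we use the gap between two consecutive ones. The outcome is Lemma \ref{monotonie}. For a half-integer $\tau$, the quantity
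\begin{equation}\label{phi}
\varphi_u(r)=\frac1{r^\tau}\Big(\frac1{r^N}\int_{B_r^+}|u|^2+r^2|\nabla u|^2\Big)^{1/2}
\end{equation}
is almost nonincreasing in $r$, provided it is so between two initial scales and the boundary is flat up to a negative power of $\tau$.

The main difficulty is to reach a scale where these two conditions hold together, since the growth rate of $u$ could increase faster than the boundary flattens. We rule this out by a three-ball inequality valid for all large $\tau$ (Proposition \ref{threeball}). Its proof uses two weights. Inside the domain we take a radial weight $W$, centered slightly inside $\Omega$. In a thin layer along the boundary we take the weight $W_0$ that agrees with $W$ on $\partial\Omega$ and is constant along normals. At the top of the layer $W_0/W$ is smaller than any power of $1/\tau$, so the two estimates can be glued although both lose powers of $\tau$.

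Several other ingredients are borrowed. The harmonic combinations in Lemma \ref{chain} are of the kind used in the reflection principles of \cite{duffin,bp}. Moving the center into the domain is done in \cite{kn,lmnn}, and weights increasing away from a Neumann boundary appear in \cite{lr}. The treatment of a rough $\lambda$ in Lemma \ref{bulk} follows \cite{lnuw}. Subtracting Taylor polynomials from potentials is classical \cite{sawyer}, and a qualitative version of Lemma \ref{monotonie} for scalar equations is in \cite{li}. The passage from doubling to Theorem \ref{cavity} follows the scheme of \cite{abrv,mr}.

Our proof uses isotropy in an essential way, and it gives no information at the front of a crack. The constants in Theorem \ref{cavity} come from compactness and are not explicit.

\section{Preliminaries}

Unless otherwise stated, $C$, $c$ and the exponents $m$ are positive constants depending only on $N,\alpha,\Lambda$. We write $B_r=B(0,r)$, $B_r^+=B_r\cap\{x_N>0\}$, and $\|\cdot\|$ for the $L^2$ norm. Given a parameter $\tau\geq 1$ and a weight $W$, we put
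$$\|U\|_W=\|W\nabla U\|+\tau\|WU\|.$$
The doubling index is $\NN(r)=\log_2\big(H(2r)/H(r)\big)$.

\begin{defin}
A field in $H^1(\Omega;\R^N)$ is admissible if its support is bounded and, in the clamped case, its trace is zero. An admissible field $U$ has data $(F,f)\in L^2\times L^2$ if
$$\int_\Omega\sigma(U):\nabla\psi=\int_\Omega F:\nabla\psi+f\cdot\psi\qquad\text{for all admissible }\psi.$$
A solution in $\Omega_r$ is a field $u\in H^1(\Omega_r;\R^N)$, with zero trace on $\Gamma_r$ in the clamped case, such that $\int\sigma(u):\nabla\psi=0$ for all admissible $\psi$ supported in $B_r$.
\end{defin}

If $U$ has data $(F,f)$ and $\chi$ is Lipschitz, then $\chi U$ has data
\begin{equation}\label{cut}
\big(\chi F+\CC(U\otimes\nabla\chi),\ \ \chi f+(F-\sigma(U))\nabla\chi\big).
\end{equation}
The same holds, with $F=0$ and $f=0$, for a solution in $\Omega_r$ and $\chi$ supported in $B_r$.

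\begin{defin}
The configuration $(h,\lambda,\mu)$ is $\eps$-flat if \eqref{ell} holds, and \eqref{reg}, \eqref{graph} hold with $\eps$ in place of $\Lambda$. A flat solution is a solution for a $0$-flat configuration, that is, for a half-space and a constant tensor $\CC_0$.
\end{defin}

For $r\le1$, the rescaling $u(r\,\cdot)$ produces a $\Lambda r^\alpha$-flat configuration. In Sections 2--7 the configuration is $\eps$-flat with $\eps\le\eps_0$, where $\eps_0=\eps_0(N,\alpha,\Lambda)$ is small.

\emph{Straightening} means the change of variables $y=(x',x_N-h(x'))$, which has Jacobian one. For $r\leq 4$ it sends $\Omega_r$ to a set lying between $B^+_{3r/4}$ and $B^+_{4r/3}$. It turns $\int\sigma(U):\nabla\psi$ into $\int\mathbb A\nabla U:\nabla\psi$, where
\begin{equation}\label{straight}
|\mathbb A(y)-\CC(0)|\le C\eps|y|^\alpha\qquad\text{for }|y|\le8.
\end{equation}

Korn's inequality $\|\nabla v\|\le C\|e(v)\|$ holds for $H^1$ fields on the half-space. By straightening, it also holds for admissible fields supported in $B_4$. Testing the equation with $\chi^2u$, we get the Caccioppoli inequality for solutions in $\Omega_r$:
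\begin{equation}\label{cacc}
\|\nabla u\|_{L^2(\Omega_s)}\le\frac C{r-s}H(r),\qquad 0<s<r\le4.
\end{equation}

We use two standard regularity facts (see \cite{adn,giaq}). Solutions satisfy $C^{1,\alpha}$ estimates up to a traction-free or clamped $C^{1,\alpha}$ boundary. A flat solution $V$ in $B_1^+$ is smooth up to $\{x_N=0\}$, and
\begin{equation}\label{smooth}
|D^jV(x)|\le C_j(1-|x|)^{-j-N/2}\|V\|_{L^2(B_1^+)}.
\end{equation}

\section{Reduction to scalar problems on the half-space}

In this section the moduli are constant. We put $\beta=\lambda+\mu$, so that $\beta\ge1/(N\Lambda)$ by \eqref{ell}.

\begin{lem}\label{chain}
Let $V$ be a smooth, possibly complex valued, solution of $\LL V=0$, and let $\theta=\dv V$. Define
$$v_1=\begin{cases}\lambda\theta+2\mu\,\partial_NV_N+\beta x_N\partial_N\theta&\text{in the traction-free case},\\ 2\mu V_N+\beta x_N\theta&\text{in the clamped case},\end{cases}$$
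and $v_2=\theta$, $v_3=V_N$, $v_{3+k}=V_k$ for $1\le k<N$. Then for each $i$ the following holds.
\begin{enumerate}
\item $\Delta v_i$ is a linear combination of the $v_j$ with $j<i$ and of their first derivatives.
\item If $V$ satisfies the boundary condition on $\{x_N=0\}$, then one of $v_i$, $\partial_Nv_i$ is equal there to such a combination.
\end{enumerate}
The coefficients are constants bounded by $C$. Neither they nor the alternative in (2) depend on $V$.
\end{lem}

\begin{proof}
The system reads $\mu\Delta V=-\beta\nabla\theta$, and its divergence gives $\Delta\theta=0$. Since $\Delta(x_Nw)=2\partial_Nw$ for harmonic $w$, we find $\Delta v_1=0$ in both cases. This proves (1).

In both cases $v_1=0$ on the boundary. In the clamped case we also have $V=0$ there, hence $\partial_NV_N=\theta$ and $(2\mu+\beta)\theta=\partial_Nv_1$. In the traction-free case, $\partial_N\sigma_{NN}=-\sum_{k<N}\partial_k\sigma_{Nk}=0$ on the boundary. Therefore, on the boundary,
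$$\beta\,\partial_N\theta=\partial_Nv_1,\qquad2\mu\,\partial_NV_N=-\lambda\theta,\qquad\partial_NV_k=-\partial_kV_N\quad(k<N).$$
This proves (2).
\end{proof}

\section{Spectrum of the half-sphere and expansion of flat solutions}

We now expand flat solutions into homogeneous ones. The terms are not orthogonal, but we show that this costs only a power of the degree.

Let $S_+=\mathbb S^{N-1}\cap\{x_N>0\}$. The half-space is a cone, so its normal is tangent to the sphere, and the Neumann condition on $\{x_N=0\}$ becomes the Neumann condition on $\partial S_+$. The Neumann (resp.\ Dirichlet) eigenfunctions of $S_+$ are the spherical harmonics that are even (resp.\ odd) in $x_N$. The eigenvalues have the form $k(k+N-2)$, and distinct ones differ by at least $1$.

\begin{defin}
Let $v$ be smooth on $B_1\cap\{x_N\ge0\}$, and let $v^{(k)}$ be the term of degree $k$ in its Taylor series at $0$. We say that $v$ is tame if $v=\sum_kv^{(k)}$ and, for every $j$, there are $C_j,m_j$ such that
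$$\|v^{(k)}\|_{C^j(\overline{B_1^+})}\le C_j(1+k)^{m_j}\qquad\text{for all }k.$$
\end{defin}

The series then converges locally uniformly with all its derivatives, and $|v|$ is bounded by a power of $(1-|x|)^{-1}$. Derivatives and linear combinations of tame functions are tame.

\begin{lem}\label{tame}
Let $v$ be smooth on $B_1\cap\{x_N\ge0\}$, with $|v|\le C(1-|x|)^{-m}$. Assume that $f=\Delta v$ is tame, and that $\partial_Nv$ or $v$ agrees on $\{x_N=0\}$ with a tame function $b$. Then $v$ is tame, with constants depending only on $N$ and those in the assumptions.
\end{lem}

\begin{proof}
We treat the Neumann case, the other being the same. Comparing Taylor series gives
$$\big(\Delta_S+k(k+N-2)\big)v^{(k)}=f^{(k-2)}\ \text{ on }S_+,\qquad\partial_Nv^{(k)}=b^{(k-1)}\ \text{ on }\partial S_+.$$
Let $Q_k$ be $v^{(k)}$ minus its $L^2(S_+)$ projection onto the Neumann eigenspace of $k(k+N-2)$. It extends to a homogeneous polynomial of degree $k$, and it solves the same problem. Subtracting a lifting of the boundary datum and using the spectral gap, we get
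$$\|Q_k\|_{L^2(S_+)}\le C(1+k)^2\big(\|f^{(k-2)}\|_{L^2(S_+)}+\|b^{(k-1)}\|_{C^2(\overline{S_+})}\big).$$
Elliptic regularity on $S_+$ then bounds each $C^j$ norm of $Q_k$ by a power of $1+k$. So $Q=\sum Q_k$ is tame.

The function $v-Q$ is harmonic, has zero normal derivative on $\{x_N=0\}$, and is bounded by a power of $(1-|x|)^{-1}$. Its even extension is a sum of homogeneous harmonic polynomials $E_k$. Orthogonality on the sphere of radius $1-1/(k+2)$ bounds $\|E_k\|_{L^2(S_+)}$ by a power of $1+k$, and the same follows for each $C^j$ norm. Hence $v-Q$ is tame.
\end{proof}

From now on, $\varphi$ is defined by \eqref{phi} with $\tau\in\{\frac32,\frac52,\dots\}$. Note that $u\mapsto\varphi_u(r)$ is a seminorm. Since $r^{\tau+N/2}\varphi_u(r)$ is nondecreasing,
\begin{equation}\label{close}
\varphi_u(r)\le C\varphi_u(s)\qquad\text{when }e^{-1/\tau}s\le r\le s.
\end{equation}

\begin{prop}\label{expansion}
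A flat solution $V$ in $B_s^+$ is the sum of its Taylor series at $0$. Let $\Pi V$ be the sum of the terms of degree less than $\tau$. Then $\Pi V$ is a flat solution in the whole half-space and, with $K_0=C\tau^m$,
\begin{align}
\varphi_{\Pi V}(r)&\le K_0(s/r)^{1/2}\varphi_V(s)&&\text{for }r\ge e^{-1/\tau}s,\label{low}\\
\varphi_{V-\Pi V}(r)&\le K_0(r/s)^{1/2}\varphi_V(s)&&\text{for }r\le s.\label{high}
\end{align}
\end{prop}

\begin{proof}
We may assume that $s=1$ and $\varphi_V(1)=1$. By \eqref{smooth} and Lemma \ref{chain}, Lemma \ref{tame} applies successively to $v_1,\dots,v_{N+2}$. So $V$ is tame, and
$$\varphi_{V^{(k)}}(r)\le C(1+k)^mr^{k-\tau}.$$
Each $V^{(k)}$ is a flat solution, because the system and the boundary condition are homogeneous.

If $k<\tau$ and $r\ge e^{-1/\tau}$, then $r^{k-\tau}\le e\,r^{-1/2}$. This gives \eqref{low}. If $k>\tau$ and $r\le e^{-1/\tau}$, then $r^{k-\tau}\le r^{1/2}e^{-(k-\tau-1/2)/\tau}$. Summing over $k$ gives \eqref{high} for such $r$. For $e^{-1/\tau}\le r\le1$, it follows from \eqref{close} and \eqref{low}.
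\end{proof}

We will also need the following consequence for blow-up limits.

\begin{lem}\label{blowup}
For every $M$ there are $\eps_M,c_M>0$ with the following property. If $\eps\le\eps_M$ and $u$ is a solution in $\Omega_4$ with $0<H(4)\le MH(1)$, then
\begin{enumerate}
\item $\|u\|_{L^2(B)}\ge c_MH(1)$ for every ball $B\subset\Omega_1$ of radius $1/4$;
\item in the traction-free case, $\Hh^{N-1}(\Gamma_4\cap\{u\ne0\})\ge c_M$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise, take counterexamples with $H(1)=1$ and with $\eps_M$, $c_M$ tending to $0$, and straighten them. By \eqref{cacc}, a subsequence converges weakly in $H^1(B_2^+)$ to a flat solution $V$. The functions and their traces converge strongly in $L^2$, so $\|V\|_{L^2(B_1^+)}=1$.

If (1) fails along the subsequence, the analytic field $V$ vanishes on a ball, so $V=0$. If (2) fails, both $V$ and $\sigma(V)e_N$ vanish on the flat boundary. The system then forces all derivatives of $V$ to vanish there, and $V=0$ by Proposition \ref{expansion}. Both cases are impossible.
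\end{proof}

\section{Tangential weights in a boundary layer}

\subsection{The flat strip}
When the vertex of the cone is sent to infinity along the boundary, radial powers become exponentials $e^{\eta\cdot x}$ with $\eta$ tangent to the boundary. We prove an estimate for these weights, beginning with its scalar one-dimensional form.

\begin{lem}\label{ode}
Let $L\ge1$ and let $\omega$ be a complex number with $|\omega|\le C$. Assume that $a'=b+f_1$ and $b'=\omega^2a+f_2$ on $[0,L]$, and that $a(L)=b(L)=0$. Then
$$\sup\,(|a|+|b|)\le CL\big(\|f_1\|_{L^1}+\|f_2\|_{L^1}+\min(|a(0)|,|b(0)|)\big).$$
\end{lem}

\begin{proof}
We may assume that ${\rm Re}\,\omega\ge0$. The function $w=b+\omega a$ satisfies $w'=\omega w+f_2+\omega f_1$. Integrating from $L$ gives $|w|\le C(\|f_1\|_{L^1}+\|f_2\|_{L^1})$. Next, $a'=-\omega a+w+f_1$. If $|\omega|\le1/L$, we integrate this from $L$. Otherwise we integrate it from $0$, and note that $|a(0)|\le L(|w(0)|+|b(0)|)$. Finally $b=w-\omega a$.
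\end{proof}

\begin{prop}\label{strip}
There is $m_0=m_0(N)\ge1$ with the following property. Consider a $0$-flat configuration. Let $\tau,L\ge1$, and let $\eta\in\R^N$ satisfy $\eta_N=0$ and $|\eta|\le12\tau$. If $U$ is admissible with data $(F,f)$, all three being compactly supported in $\{0\le x_N\le L/\tau\}$, then
$$\|U\|_{e^{\eta\cdot x}}\le CL^{m_0}\big(\|e^{\eta\cdot x}F\|+\tau^{-1}\|e^{\eta\cdot x}f\|\big).$$
\end{prop}

\begin{proof}
By scaling we take $\tau=1$. Let $v=e^{\eta\cdot x}U$, and let $\xi$ be the Fourier variable dual to $x'$. For all $\psi\in H^1$, with zero trace in the clamped case,
$$\int\CC_0(\nabla v-v\otimes\eta):(\nabla\psi+\psi\otimes\eta)=\int e^{\eta\cdot x}\big(F:(\nabla\psi+\psi\otimes\eta)+f\cdot\psi\big).$$
Take for $\psi$ the part $v^\sharp$ of $v$ with frequencies $|\xi|\ge\xi_0$. By Plancherel's theorem, $v$ may be replaced by $v^\sharp$ on the left. Since $\|v^\sharp\|\le\xi_0^{-1}\|\nabla v^\sharp\|$, Korn's inequality gives
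$$\|v^\sharp\|_{H^1}\le C(\|e^{\eta\cdot x}F\|+\|e^{\eta\cdot x}f\|),$$
once $\xi_0$ is fixed large enough.

Now fix $|\xi|<\xi_0$ and let $\zeta=\xi+i\eta'$. A hat denotes the Fourier transform in $x'$, evaluated at $\zeta$. Let $Y(x_N)$ be the transform of the pair $\big(U,(\sigma(U)-F)e_N\big)$. The coefficient of $\partial_NU$ in $\sigma(U)e_N$ is the invertible matrix ${\rm diag}(\mu,\dots,\mu,\lambda+2\mu)$. So the equation takes the form
$$Y'=\mathcal MY+\mathcal F,\qquad|\mathcal M|\le C,\qquad|\mathcal F|\le C(|\hat F|+|\hat f|),$$
with a constant matrix $\mathcal M=\mathcal M(\zeta)$. We have $Y(L)=0$. The boundary condition says that $Y(0)$ lies in the subspace $\mathcal Y$ where the second block (traction-free case) or the first block (clamped case) vanishes.

The solutions of $Z'=\mathcal MZ$ correspond to the solutions of $\LL V=0$ of the form $e^{i\zeta\cdot x'}\hat V(x_N)$. For these, the functions of Lemma \ref{chain} can be written as
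$$v_j=e^{i\zeta\cdot x'}\ell_jZ,\qquad\partial_Nv_j=e^{i\zeta\cdot x'}\ell_j^*Z,\qquad\Delta v_j=e^{i\zeta\cdot x'}(\ell_j^{**}-\omega^2\ell_j)Z.$$
Here $\omega^2=\zeta\cdot\zeta$, each $\ell_j$ is a linear form that is affine in $x_N$ with bounded coefficients, and $\ell^*:=\ell'+\ell\mathcal M$. The value of $Z$ at any given point is arbitrary. Hence part (1) of Lemma \ref{chain} is an identity between linear forms, and part (2) is an identity between their restrictions to $\mathcal Y$ at $x_N=0$.

We apply these identities to $Y$. Put $a_j=\ell_jY$, $b_j=\ell_j^*Y$ and $M_j=\sum_{k\le j}\sup(|a_k|+|b_k|)$, with $M_0=0$. On $[0,L]$ we obtain
$$|a_j'-b_j|+|b_j'-\omega^2a_j|\le C(L|\mathcal F|+M_{j-1}),$$
together with $\min(|a_j(0)|,|b_j(0)|)\le CM_{j-1}$. Lemma \ref{ode} gives
$$M_j\le CL^2(\|\mathcal F\|_{L^1}+M_{j-1}).$$
The components of $V$ are among the $v_j$, so $|Y|\le CM_{N+2}\le CL^{2N+4}\|\mathcal F\|_{L^1}$. This bounds $\hat U$ in $H^1(0,L)$ by $CL^{2N+5}\|\mathcal F\|_{L^2}$. We conclude by squaring and integrating over $|\xi|<\xi_0$.
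\end{proof}

\subsection{The curved layer}
We fix $\gamma=\alpha/(4m_0)$. For real $\tau\ge\tau_0$, where $\tau_0$ is a large constant, we set
$$\delta=\sqrt\eps+\tau^{-\gamma/2},\qquad d=\tau^{\gamma-1},\qquad p=\delta e_N.$$
By the choice of $\eps_0$ and $\tau_0$, we may assume that $\delta\le1/16$ and that $\delta$, $\eps/\delta$ and $d/\delta$ are as small as we wish. On the annulus $\mathcal A=\{1/8<|x-p|<4\}$ we define
$$W=e^{\tau\Phi},\qquad\Phi=-t+\delta t^2,\qquad t=\log|x-p|.$$
Then $|\nabla\Phi|\le12$ and $|D^2\Phi|\le C$. Our fields will be supported in the smaller annulus $\mathcal A_0=\{1/4\le|x|\le2\}$.

Let $\rho(x)=\dist(x,\partial\Omega)$, and let $\pi(x)$ be a Borel choice of a nearest point on $\partial\Omega$. On the layer $\mathcal S=\overline\Omega\cap\mathcal A_0\cap\{\rho\le d\}$ we define
$$W_0(x)=W(\pi(x)).$$
The segment from $\pi(x)$ to $x$ is directed by the inner normal $\mathbf n$ at $\pi(x)$. For $y$ on this segment, $(p-y)\cdot\mathbf n=\delta+O(\eps+d)$, and therefore $c\delta\le\nabla\Phi(y)\cdot\mathbf n\le C\delta$. Consequently
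\begin{equation}\label{tilt}
e^{c\delta\tau\rho}\,W_0\le W\le e^{C\delta\tau\rho}\,W_0\qquad\text{on }\mathcal S.
\end{equation}

\begin{prop}\label{layer}
If $U$ is admissible with data $(F,f)$, all three being supported in $\mathcal S$, then
$$\|U\|_{W_0}\le C\tau^{\alpha/4}\big(\|W_0F\|+\tau^{-1}\|W_0f\|\big).$$
\end{prop}

\begin{proof}
Let $s=\tau^{-1/(1+\alpha)}$. Then
$$s\ge10d,\qquad\tau s^{1+\alpha}=1,\qquad s^\alpha=(\tau s)^{-1}\le\tau^{-\alpha/2}.$$
Take a partition of unity $(\chi_j)$ near $\mathcal S$, with $|\nabla\chi_j|\le C/s$, subordinate to balls $B(z_j,s)$ that are centered on $\partial\Omega$, meet $\mathcal S$, and have bounded overlap.

Let $P_j$ be the orthogonal projection onto the tangent space at $z_j$, and put $\eta_j=\tau P_j\nabla\Phi(z_j)$. The normal varies by at most $Cs^\alpha$ in $B(z_j,2s)$. So for $x\in\mathcal S\cap B(z_j,s)$ we have $\pi(x)=z_j+P_j(x-z_j)+O(s^{1+\alpha})$, and hence
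\begin{equation}\label{compare}
C^{-1}W_0(x)\le W(z_j)\,e^{\eta_j\cdot(x-z_j)}\le CW_0(x).
\end{equation}

By isotropy, we may rotate the variables and the fields so that the tangent plane at $z_j$ is horizontal. We then straighten the boundary near $z_j$ and freeze the coefficients at $z_j$. This does not change $\eta_j\cdot(x-z_j)$. By \eqref{cut} and \eqref{straight}, $\chi_jU$ becomes an admissible field for a $0$-flat configuration. It is supported in a strip of height $2d$, as are its data $(F_j,f_j)$, and
$$|F_j|+\frac{|f_j|}\tau\le C\Big(|F|+\frac{|f|}\tau+\tau^{-\alpha/2}\big(|\nabla U|+\tau|U|\big)\Big)\mathbf 1_{B(z_j,s)}.$$
We apply Proposition \ref{strip} with $L=2\tau^\gamma$, use \eqref{compare}, and sum the squares over $j$. This gives
$$\|U\|_{W_0}\le C\tau^{\alpha/4}\big(\|W_0F\|+\tau^{-1}\|W_0f\|+\tau^{-\alpha/2}\|U\|_{W_0}\big).$$
The last term is absorbed when $\tau_0$ is large.
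\end{proof}

\section{A three-ball inequality at the boundary}

We keep the notation of the previous section. The next lemma is an interior Carleman estimate of a known type. We prove it because the dependence on $\delta$ matters.

\begin{lem}\label{bulk}
Let $U\in H^1(\R^N;\R^N)$ satisfy $\LL U=f+\nabla b$, where $f,b\in L^2$ and all three are supported in $\mathcal A_0$. Then
$$\|U\|_W\le C\tau\big(\|Wf\|+\|Wb\|\big).$$
\end{lem}

\begin{proof}
Let $v\in H^2$ be scalar and compactly supported in $\mathcal A$. In polar coordinates about $p$, put $w=e^{(N-2)t/2}Wv$ and $a=1-2\delta t\in[\frac12,\frac32]$. Then $e^{(N+2)t/2}W\Delta v=Sw+Aw$, where
$$S=\partial_t^2+\Delta_S+\tau^2a^2-\tfrac{(N-2)^2}4,\qquad A=2\tau a\,\partial_t-2\tau\delta.$$
Integration by parts on $\R\times\mathbb S^{N-1}$ gives
$$\|Sw+Aw\|^2\ge2\langle Sw,Aw\rangle=8\delta\tau\int(\partial_tw)^2+\tau^2a^2w^2.$$
Since $\langle Aw,w\rangle=0$, we also have $\|\nabla w\|^2\le C\tau^2\|w\|^2+\|Sw+Aw\|\,\|w\|$. Hence
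\begin{equation}\label{carl}
\|v\|_W\le C(\delta\tau)^{-1/2}\|W\Delta v\|.
\end{equation}

Next, let $v,X\in L^2$ be supported in $\mathcal A_0$, with $\Delta v=\dv X$. We claim that
\begin{equation}\label{carldiv}
\|v\|_W\le C(\tau/\delta)^{1/2}\|WX\|.
\end{equation}
Extend $\Phi$ to a bounded $12$-Lipschitz function on $\R^N$, and solve $\Delta\tilde v-(20\tau)^2\tilde v=\dv X$ in $H^1(\R^N)$. Testing with $W^2\tilde v$ gives $\|\tilde v\|_W\le C\|WX\|$. Take $\chi\in C_c^\infty(\mathcal A)$ equal to $1$ near $\mathcal A_0$, with $\|\chi\|_{C^2}\le C$. Then
$$\Delta(v-\chi\tilde v)=-(20\tau)^2\chi\tilde v-2\nabla\chi\cdot\nabla\tilde v-\tilde v\Delta\chi,$$
and the weighted $L^2$ norm of the right side is at most $C\tau\|WX\|$. The claim follows from \eqref{carl} applied to $v-\chi\tilde v$.

We come to the system. Put
$$\theta=\dv U,\qquad J_{ik}=\partial_kU_i-\partial_iU_k,\qquad q=\frac{(\lambda+2\mu)\theta-b}\mu.$$
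Dividing the equation by the Lipschitz function $\mu$, we get $\dv J+\nabla q=G$, where
$$G=\mu^{-1}\big(f-2e(U)\nabla\mu\big)+(\lambda\theta-b)\nabla(\mu^{-1}).$$
It follows that
$$\Delta q=\dv G,\qquad\Delta J_{ik}=\partial_kG_i-\partial_iG_k,\qquad\Delta U=\dv(J+\theta I).$$
Applied to the first two equations, \eqref{carldiv} gives $\|Wq\|+\|WJ\|\le C(\delta\tau)^{-1/2}\|WG\|$. Applied to the third, with $|\theta|\le C(|q|+|b|)$, it then gives
$$\|U\|_W\le C\delta^{-1}\|WG\|+C(\tau/\delta)^{1/2}\|Wb\|.$$
Finally $|G|\le C(|f|+|b|+\eps|\nabla U|)$. The last term is absorbed since $\eps/\delta$ is small, and we conclude because $\delta^{-1}\le\tau$.
\end{proof}

\begin{prop}\label{threeball}
There is a constant $C_0$ such that, for every solution $u$ in $\Omega_2$ and every $\tau\ge\tau_0$,
\begin{equation}\label{3b}
H(1)\le2^{C_0\delta\tau}\max\big(2^\tau H(1/2),\,2^{-\tau}H(2)\big).
\end{equation}
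\end{prop}

\begin{proof}
Let $\mathcal E=\{\frac12-\delta\le|x|\le2-2\delta\}$. Let $\chi$ be a radial cutoff equal to $1$ on $\mathcal E$ and supported in $\{\frac12-2\delta\le|x|\le2-\delta\}$, with $|D^j\chi|\le C\delta^{-j}$ for $j\le2$. Denote by $\mathcal E'$ the union of the two rings of width $\delta$ in which $\chi$ varies. With $Z=|\nabla u|+\tau|u|$, extended by zero outside $\Omega$, we define
$$X_0=\|WZ\|_{L^2(\mathcal E\cap\{\rho\le2/\tau\})},\qquad X_1=\|WZ\|_{L^2(\mathcal E\cap\{\rho>2/\tau\})},$$
and $X'=\|WZ\|_{L^2(\mathcal E')}$.

Let $\chi_0$ be a function of $\rho$, equal to $1$ for $\rho\le d/2$ and to $0$ for $\rho\ge d$, with $|\nabla\chi_0|\le2/d$. By \eqref{cut}, the data of $\chi\chi_0u$ satisfy $|F|+|f|/\tau\le CZ$. They vanish outside $\mathcal S\cap(\mathcal E'\cup\{\rho\ge d/2\})$. By \eqref{tilt}, the following holds on $\mathcal S$: $W_0\le W$ everywhere, $W\le CW_0$ where $\rho\le2/\tau$, and $W_0\le e^{-c\tau^{\gamma/2}}W$ where $\rho\ge d/2$. Proposition \ref{layer} therefore gives
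$$X_0\le C\tau\big(X'+e^{-c\tau^{\gamma/2}}X_1\big).$$

Let $\chi_1$ be smooth, equal to $0$ for $\rho\le1/\tau$ and to $1$ for $\rho\ge2/\tau$, with $|D^j\chi_1|\le C\tau^j$ for $j\le2$. For $\tilde\chi=\chi\chi_1$ we have
$$\LL(\tilde\chi u)=\sigma(u)\nabla\tilde\chi+\dv\big(\mu(u\otimes\nabla\tilde\chi+\nabla\tilde\chi\otimes u)\big)+\nabla(\lambda\,u\cdot\nabla\tilde\chi).$$
This has the form $f+\nabla b$ with $|f|+|b|\le C\tau^2Z$, and $f,b$ vanish outside $\mathcal E'\cup(\mathcal E\cap\{\rho\le2/\tau\})$. Lemma \ref{bulk} gives
$$X_1\le C\tau^3(X'+X_0).$$

Since $\tau^4e^{-c\tau^{\gamma/2}}$ is small, the two inequalities imply $X_0+X_1\le C\tau^4X'$. On $\mathcal A_0$ we have $|\Phi+\log|x||\le C\delta$. Together with \eqref{cacc}, this yields
$$\|u\|_{L^2(\Omega_1\setminus\Omega_{1/2})}\le e^{C\delta\tau}(X_0+X_1)$$
and
$$X'\le C\tau e^{C\delta\tau}\big(2^\tau H(1/2)+2^{-\tau}H(2)\big).$$
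As $\delta\tau\ge\sqrt\tau$, the constants and the powers of $\tau$ can be absorbed in $2^{C_0\delta\tau}$.
\end{proof}

\begin{cor}\label{step}
There is a constant $T_0$ with the following property. Let $u$ be a solution in $\Omega_2$ with $H(1)>0$, and let $T\ge\max(\NN(1),T_0)$. Then $H(1/2)>0$ and
$$\NN(1/2)\le\big(1+5C_0(\sqrt\eps+T^{-\gamma/2})\big)T.$$
\end{cor}

\begin{proof}
Put $\delta'=\sqrt\eps+T^{-\gamma/2}$ and $\tau=(1+3C_0\delta')T$. For $\eps_0$ small and $T_0$ large we have $\tau_0\le\tau\le2T$, so that $\delta\tau\le2\delta'T$. Then
$$2^{C_0\delta\tau-\tau}H(2)\le2^{-C_0\delta'T}H(1)<H(1).$$
The maximum in \eqref{3b} is therefore its first term. This gives $\NN(1/2)\le\tau+2C_0\delta'T$.
\end{proof}

\begin{rem}\label{interior}
For a solution in the full ball $B_2$, Lemma \ref{bulk} alone gives \eqref{3b} with norms over full balls. Rescaling and optimizing in $\tau$, we recover the interior inequality (see \cite{lnuw})
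$$\|u\|_{L^2(B(x,r))}\le C\|u\|_{L^2(B(x,r/2))}^{c}\|u\|_{L^2(B(x,2r))}^{1-c},$$
valid for all $r$ below a constant. In particular, a solution in a connected open set that vanishes on a ball is zero.
\end{rem}

\section{A monotonicity Lemma}

Corollary \ref{step} allows the doubling index to grow a little at each scale, so it does not by itself give a finite order of vanishing. The next lemma covers infinitely many scales at once.

\begin{lem}\label{monotonie}
There are constants $C,m$ such that the following holds with $K=C\tau^m\geq 1$, for every $\tau\in\{\frac32,\frac52,\dots\}$. Let $u$ be a solution in $B_1^+$, traction-free or clamped on $\{x_N=0\}$, for a measurable tensor $\mathbb A$ in place of $\CC$. Assume that
\begin{enumerate}
\item $|\mathbb A-\CC_0|\le(4K)^{-2}$, for a constant isotropic $\CC_0$ satisfying \eqref{ell};
\item $\varphi_u(\vartheta)\ge\varphi_u(1)$, for some $0<\vartheta\le(8K)^{-2}$.
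\end{enumerate}
Then
$$\varphi_u(r)\le6K^2\varphi_u(s)\qquad\text{whenever }0<s\le\vartheta\text{ and }s\le r\le1.$$
\end{lem}

\begin{proof}
Fix $s\le\vartheta$. Let $M=\max_{[s,1]}\varphi_u$ and $\epsilon=\sup|\mathbb A-\CC_0|$. Put $r_j=e^{-j/\tau}$, and let $n$ be the first index with $r_n\le s$. By \eqref{close}, $\varphi_u(r_j)\le CM$ for $0\le j\le n$.

We view $u$ as a solution of the flat problem with right-hand side $F=(\CC_0-\mathbb A)\nabla u$. Write $F=\sum_{j=0}^nF_j$, where $F_j$ is the restriction of $F$ to $B_{r_j}\setminus B_{r_{j+1}}$ for $j<n$, and $F_n$ is its restriction to $B_{r_n}$. By the Lax-Milgram theorem and Korn's inequality, there is $V_j\in H^1(B_1^+)$, vanishing on the flat boundary in the clamped case, such that $\|\nabla V_j\|\le C\|F_j\|$ and
$$\int\CC_0\nabla V_j:\nabla\psi=\int F_j:\nabla\psi$$
for all admissible $\psi$ supported in $B_1$. In the traction-free case we subtract from $V_j$ its mean on $B^+_{r_j}$. Poincar\'e's inequality gives
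$$\|V_j\|_{L^2(B_r^+)}\le Cr(r/r_j)^{N/2}\|\nabla V_j\|\qquad\text{for }r_j\le r\le1.$$
Using also \eqref{close}, we obtain
\begin{equation}\label{Vj}
\varphi_{V_j}(r)\le C\epsilon M(r_j/r)^{\tau-1}\le C\epsilon M(r_j/r)^{1/2}\qquad\text{for }r_{j+1}\le r\le1.
\end{equation}

For $j<n$, $V_j$ is a flat solution in $B^+_{r_{j+1}}$. We use \eqref{high} for $r\le r_{j+1}$, and \eqref{low} together with \eqref{Vj} for $r\ge r_{j+1}$. This gives
$$\varphi_{V_j-\Pi V_j}(r)\le CK_0\,\epsilon M\min(r/r_j,\,r_j/r)^{1/2}\qquad\text{for }0<r\le1.$$
The sum of these minima over $j$ is at most $C\tau$. Hence
$$V=u-V_n-\sum_{j<n}(V_j-\Pi V_j)$$
satisfies $\varphi_{u-V}\le C\tau K_0\,\epsilon M$ on $[s,1]$. Moreover $V$ is a flat solution in $B_1^+$, since each $\Pi V_j$ is one.

We estimate $\Pi V$ by \eqref{low} at radius $s$, and $V-\Pi V$ by \eqref{high} at radius $1$. Returning to $u$, we find, with $K=C\tau K_0^2$,
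\begin{equation}\label{key}
\varphi_u(r)\le K\Big((s/r)^{1/2}\varphi_u(s)+r^{1/2}\varphi_u(1)+\epsilon M\Big)\qquad\text{for }s\le r\le1.
\end{equation}
By (1), this implies $M\le2K(\varphi_u(s)+\varphi_u(1))$. We insert this bound in \eqref{key} with $r=\vartheta$, and use (2):
$$\varphi_u(1)\le\varphi_u(\vartheta)\le K\varphi_u(s)+\tfrac18\varphi_u(1)+\tfrac18\big(\varphi_u(s)+\varphi_u(1)\big).$$
Thus $\varphi_u(1)\le2K\varphi_u(s)$, and $M\le6K^2\varphi_u(s)$.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r_0\leq 1$ with $\Lambda r_0^\alpha\le\eps_0$. Let $T=\NN(R)+T_1$, where $T_1\ge T_0$ is a large constant. It suffices to show that $\NN(r)\le CT$ for all $r\le R$.

At scale $2^{-k}R$ the configuration is $2^{-k\alpha}\eps_0$-flat, and the square roots of these numbers are summable. Iterating Corollary \ref{step}, we get $\NN(2^{-k}R)\le T\exp(C+CkT^{-\gamma/2})$. So there is $C_1\geq1$, independent of $T_1$, such that
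\begin{equation}\label{first}
\NN(2^{-k}R)\le C_1T\qquad\text{for }0\le k\le T^{\gamma/2}.
\end{equation}

Pick $\tau\in\{\frac32,\frac52,\dots\}$ between $3C_1T$ and $4C_1T$, and let $K$ be as in Lemma \ref{monotonie}. Let $l$ be the least integer with $\vartheta:=2^{-l}\le(8K)^{-2}$. By \eqref{straight}, there is an integer $k_1$ with $2\le k_1\le C\log T$ such that, after rescaling by $2^{-k_1}R$ and straightening, assumption (1) of Lemma \ref{monotonie} holds. We also have $6\le l\le C\log T$. Both logarithmic bounds come from the fact that $K$ is polynomial in $\tau$. For $T_1$ large they give
\begin{equation}\label{room}
k_1+l+1\le T^{\gamma/2}.
\end{equation}

We now work at this new scale, and we call $\tilde u$ the straightened solution. By \eqref{cacc},
$$H(r/2)\le r^{\tau+N/2}\varphi_{\tilde u}(r)\le CH(4r)\qquad\text{for }r\le1.$$
Using \eqref{first} and \eqref{room}, we get, for $T_1$ large,
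$$\vartheta^\tau\varphi_{\tilde u}(\vartheta)\ge H(\vartheta/2)\ge2^{-C_1T(l+3)}H(4)\ge c\,2^{-2C_1Tl}\varphi_{\tilde u}(1)\ge\vartheta^\tau\varphi_{\tilde u}(1).$$
This is assumption (2). For $r\le\vartheta$, we apply Lemma \ref{monotonie} to the radii $r/4$ and $4r$, and find
$$H(2r)\le CK^216^\tau H(r)\le2^{CT}H(r).$$

In the original variables, this proves $\NN(r)\le CT$ for $r\le2^{-k_1-l}R$. For larger $r\le R$, $\NN(r)$ is bounded by the sum of two consecutive indices in \eqref{first}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sucp}]
Assume that $u\not\equiv0$, and center the coordinates at any point of $\Gamma$. By Remark \ref{interior}, $H(R)>0$ for small $R$. Theorem \ref{main} bounds $\NN(r)$ for all small $r$. So $H(r)$ is bounded below by a power of $r$, which excludes (1). Lemma \ref{blowup}(2) applies at every small scale, so no point of $\Gamma$ is a density point of $\Gamma\cap\{u=0\}$. This excludes (2).
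\end{proof}

\begin{proof}[Proof of Theorem \ref{cavity}]
Constants may now depend on all the quantities listed in the statement. We write $E=\BB\setminus\overline D$, and we normalize $u_D$ to be orthogonal to $\mathcal R$ in $L^2(\partial\BB)$.

By the Arzel\`a-Ascoli theorem, $\mathcal D$ is compact for the $C^1$ convergence of boundaries. Along a converging sequence, the sets $E$ are images of their limit under diffeomorphisms that tend to the identity in $C^1$ and fix a neighborhood of $\partial\BB$. After pulling back, the solutions converge in $H^1$. In particular the $u_D$ are uniformly bounded in $H^1(E)$, and in $C^{1,\alpha}$ away from $\partial\BB$. Since $g\ne0$, Remark \ref{interior} shows that $u_D$ is not rigid on any ball.

\smallskip
\emph{Step 1: a lower bound for the strain.}
Let $R=\min(r_0,1/(2\Lambda))$. By compactness,
$$\|u_D-\mathbf r\|_{L^2(E\cap B(z,R))}\ge c$$
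for all $D\in\mathcal D$, $z\in\partial D$ and $\mathbf r\in\mathcal R$. The norms of $\mathbf r$ on $E\cap B(z,R)$ and on $E\cap B(z,2R)$ are comparable. Hence the doubling index of $u_D-\mathbf r$ at $z$ and at radius $R$ is bounded, uniformly in $D$, $z$ and $\mathbf r$.

The field $u_D-\mathbf r$ is a traction-free solution near $z$. By Theorem \ref{main} and Lemma \ref{blowup}(1), there are $r_1,c,M>0$ such that $\|u_D-\mathbf r\|_{L^2(B)}\ge cr^M$ whenever $r\le r_1$ and $B\subset E\cap B(z,r)$ is a ball of radius $r/4$. We minimize over $\mathbf r$ and use Korn's inequality in $B$. For all such balls,
\begin{equation}\label{lower}
\int_B|e(u_D)|^2\ge c\,r^{2M}.
\end{equation}

\smallskip
\emph{Step 2: an upper bound.}
Write $u_i=u_{D_i}$ and $E_i=\BB\setminus\overline{D_i}$. Let $G$ be the component of $E_1\cap E_2$ adjacent to $\partial\BB$, and let $A=E_1\setminus\overline G$. Then
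$$\partial A\subset\partial D_1\cup(\partial D_2\cap\partial G),$$
so $A$ has finite perimeter. The field $\sigma(u_1)u_1$ is continuous on $\overline{E_1}\setminus\partial\BB$, and its divergence in $E_1$ is $\sigma(u_1):e(u_1)$. After localizing it, translating it into $E_1$ and mollifying, we can apply the Gauss-Green formula on $A$ (see \cite{afp}).

Almost everywhere on $\partial^*A\cap\partial D_i$, the normal to $A$ is normal to $\partial D_i$, so that $\sigma(u_i)\nu=0$. The boundary integrand therefore vanishes on $\partial D_1$, and equals $\sigma(u_1-u_2)\nu\cdot u_1$ on the rest of $\partial^*A$. We obtain
\begin{equation}\label{upper}
\int_{E_1\setminus\overline G}|e(u_1)|^2\le C\sup_{\partial G\setminus\partial\BB}|e(u_1)-e(u_2)|.
\end{equation}
The same holds with the indices exchanged.

\smallskip
\emph{Step 3: smallness near $\Sigma$.}
Let $w=u_1-u_2-\mathbf r$, with $\|w\|_{L^2(\Sigma)}\le\epsilon$. Then $\mathbf r$ is bounded. Since $w$ is traction-free on $\partial\BB$, it is bounded in $C^1$ near $\partial\BB$. By interpolation, its trace is $O(\sqrt\epsilon)$ in $H^{1/2}$ on a smaller portion of $\Sigma$.

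Fix a small ball $B_0$ centered on that portion. Extend $w$ to $B_0\setminus\BB$, with $H^1$ norm $O(\sqrt\epsilon)$ there. Since the traction vanishes, the extension satisfies $\|\LL w\|_{H^{-1}(B_0)}\le C\sqrt\epsilon$. It therefore differs by $O(\sqrt\epsilon)$ in $H^1$ from a solution in $B_0$, and that solution is $O(\sqrt\epsilon)$ outside $\BB$. By Remark \ref{interior}, there is a fixed ball $B'\Subset\BB\cap B_0$ such that
\begin{equation}\label{small}
\|w\|_{L^2(B')}\le C\epsilon^c.
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
If the theorem fails, there are pairs $D_1^j,D_2^j$ satisfying the hypothesis with some $\epsilon_j$, and whose Hausdorff distance satisfies
\begin{equation}\label{absurd}
d_j>j\,|\log\epsilon_j|^{-1/j}.
\end{equation}
Since $d_j$ is bounded, $\epsilon_j\to0$. Passing to a subsequence, we may assume that $D_i^j\to D_i$. For the limit pair, \eqref{small} and Remark \ref{interior} show that $u_1-u_2$ is rigid in $G$. By \eqref{upper}, $u_i$ is locally rigid in $E_i\setminus\overline G$, so this open set is empty for $i=1,2$. Hence $D_1=D_2$.

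For large $j$, the two boundaries are therefore the graphs of functions $h_1,h_2$ of slope at most $1/10$, in finitely many fixed charts, and $h_1-h_2\to0$ uniformly. We drop the index $j$ from the sets and the functions. In each chart $E_1\cap E_2$ is the region above the graph of $\max(h_1,h_2)$. So every $x\in\partial G\setminus\partial\BB$ is the vertex of a truncated cone of fixed size, with axis $e_N$, contained in $E_1\cap E_2$.

For small $s$, we can join $B'$ to $B(x+se_N,cs)$ by a chain of at most $C\log(1/s)$ balls to which Remark \ref{interior} applies. Starting from \eqref{small}, we find that $\|w\|_{L^2}\le C\epsilon_j^{\,s^b}$ on the last ball, for a fixed $b>0$. The interior gradient estimate and the $C^{1,\alpha}$ bound give
$$|\nabla w(x)|\le Cs^\alpha+Cs^{-1-N/2}\epsilon_j^{\,s^b}.$$
With $s=|\log\epsilon_j|^{-1/(2b)}$, we see that the right side of \eqref{upper} is at most $C|\log\epsilon_j|^{-\alpha/(2b)}$.

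Up to exchanging the indices, there is a point $x'$ in one of the charts where $r:=h_2(x')-h_1(x')\ge d_j$. Let $z=(x',h_1(x'))$. The ball of radius $r/4$ centered at $z+\frac r2e_N$ lies in $(E_1\setminus\overline G)\cap B(z,r)$, and $r\le r_1$ for large $j$. Comparing \eqref{lower} with \eqref{upper}, we get
$$d_j^{2M}\le C|\log\epsilon_j|^{-\alpha/(2b)}.$$
This contradicts \eqref{absurd} for large $j$.
\end{proof}

\end{document}
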